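\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Strong interactions for long-range kinks]{Strongly interacting kinks with long-range tails for scalar fields on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
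We consider the scalar field equation
\[
\partial_t^2\phi-\partial_x^2\phi+U'(\phi)=0
\]
with a potential that vanishes to order $2m\geq4$ at one of its vacua, as in the $\phi^8$ model. The kinks have algebraic tails, and their interaction is nonlinear at leading order. We prove the force law predicted by Manton and by Christov et al., with its constants, for kink-antikink and kink-kink configurations. We also prove that, up to translations, there is exactly one strongly interacting kink-antikink pair. Its kinks separate like $t^{2(m-1)/(3m-1)}$. The proof combines profiles that are accurate to every order with a bound on the pressure of the radiation between the kinks.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction of the equation}

We study real solutions of
\begin{equation}\tag{SF}\label{SF}
\partial_t^2\phi-\partial_x^2\phi+U'(\phi)=0,\qquad (t,x)\in\R\times\R .
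\end{equation}
The potential $U$ is smooth and non-negative, and its zeros are called vacua. The flow preserves the energy
\[
E(\phi)=\frac12\int(\partial_t\phi)^2+E_p(\phi),\qquad E_p(\phi)=\int\Big(\frac12(\partial_x\phi)^2+U(\phi)\Big).
\]
Throughout the paper we assume that, for some integer $m\geq2$,
\begin{equation}\label{hypU}
U(\phi)=\tfrac12\phi^{2m}+O(\phi^{2m+1})\ \text{ near }0,\qquad U>0\ \text{ on }(0,1),\qquad U(1)=0,\quad U''(1)>0 .
\end{equation}
Any positive coefficient of $\phi^{2m}$ can be brought to $\frac12$ by scaling $(t,x)$. The main examples are the potentials $U=\frac12\phi^{2m}(1-\phi^2)^2$. The case $m=2$ is the $\phi^8$ model, see \cite{Lohe,Manton}. All solutions belong to the energy space and are global (Appendix \ref{app}).

\subsection{Kinks and static profiles}

The kink $H$ is the static solution defined by $H'=\sqrt{2U(H)}$ and $H(0)=\frac12$. It joins $0$ to $1$, and its energy, or mass, is
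\[
M=\int H'^2=\int_0^1\sqrt{2U}.
\]
We use the exponents
\[
\nu=\frac1{m-1},\qquad \beta=1+2\nu=\frac{m+1}{m-1}>1,\qquad \gamma=\frac{2}{\beta+2}=\frac{2(m-1)}{3m-1}.
\]
The kink tends to $1$ exponentially fast. On the other side it has a long-range tail:
\[
H(x)\sim(\nu/|x|)^{\nu}\quad\text{as }x\to-\infty .
\]

We place a kink $H(x-z)$ at $z\gg1$ and its reflection $\sigma H(-x-z)$ at $-z$, so that the long-range tails face each other. The sign $\sigma=1$ gives a kink-antikink configuration $1\to0\to1$. The sign $\sigma=-1$ gives a kink-kink configuration $-1\to0\to1$, and in that case we also assume that $U$ is even.

Between the kinks the field equation is nonlinear at leading order, so the two tails cannot be added. We use instead the \emph{static profile} $\Phi_z$, constructed in Lemma \ref{lem:static}. It equals the two kinks for $|x|\geq z$. On $[-z,z]$ it solves $\Phi''=U'(\Phi)$, satisfies $\Phi(-x)=\sigma\Phi(x)$, and is small away from the kinks. We measure perturbations with the norm
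\[
\|w\|_z^2=\int\big(w_x^2+\rho^{-2}w^2\big),\qquad \rho=1+(z-|x|)_+ .
\]
The outward motion of the two kinks is generated by $-e$, where
\[
e=H'(x-z)+\sigma H'(-x-z).
\]

\subsection{Force law, pairs and main theorems}

Set
\begin{equation}\label{kappa}
I_{1}=\int_1^\infty\frac{ds}{\sqrt{s^{2m}-1}},\qquad I_{-1}=\int_0^\infty\frac{ds}{\sqrt{s^{2m}+1}},\qquad \kappa=\frac12I_\sigma^{\,\beta+1}.
\end{equation}
By formal arguments, Manton \cite{Manton} for $m=2$ and Christov et al.\ \cite{CDD2} for general $m$ predicted that kinks located at $\pm q$ obey
\begin{equation}\label{Newton}
Mq''=-\sigma\kappa\,q^{-\beta-1}.
\end{equation}
For $m=2$ this is an attraction of about $1.48\,q^{-4}$ and a repulsion of about $5.91\,q^{-4}$. Equation \eqref{Newton} is invariant under $q\mapsto\lambda q(\lambda^{-1-\beta/2}\,\cdot)$. Our first result is that it governs \eqref{SF} in the limit $\lambda\to\infty$.

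\begin{theo}[Force law]\label{thm:force}
Let $\sigma=\pm1$, and let $q$ be a positive solution of \eqref{Newton} on $[0,S]$. Let $\phi_\lambda$ be solutions of \eqref{SF} such that, with $z=\lambda q(0)$ and as $\lambda\to\infty$,
\[
\|\phi_\lambda(0)-\Phi_z\|_z+\|\partial_t\phi_\lambda(0)+\lambda^{-\beta/2}q'(0)\,e\|_{L^2}=o(\lambda^{-\beta/2}).
\]
Then, for $\lambda$ large, there exist $C^1$ functions $x_\pm=y\pm z$ on $[0,\lambda^{1+\beta/2}S]$ such that
\[
\sup_t\|\phi_\lambda(t,\cdot+y(t))-\Phi_{z(t)}\|_{z(t)}=o(\lambda^{-\beta/2}),
\]
and $\lambda^{-1}x_\pm(\lambda^{1+\beta/2}s)\to\pm q(s)$ in $C^1([0,S])$.
\end{theo}

The assumption on the data makes the energy of the radiation small compared with the interaction energy, which is of order $\lambda^{-\beta}$. No symmetry is required.

We turn to infinite times, with $\sigma=1$. The energy $2M$ is the least one that allows a field equal to $1$ at $\pm\infty$ to come arbitrarily close to the vacuum $0$. Following \cite{JKL}, we make the following definition.

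\begin{defi}\label{def:pair}
A solution $\phi$ of \eqref{SF} with $\phi(t)-1\in H^1(\R)$ is a \emph{strongly interacting kink-antikink pair}, or simply a \emph{pair}, if $E(\phi)\leq2M$ and $\inf_x\phi(t,x)\to0$ as $t\to+\infty$.
\end{defi}

\begin{theo}[Existence and uniqueness of the pair]\label{thm:pair}
Let $\sigma=1$ and $A=\big(\frac{(\beta+2)^2\kappa}{2\beta M}\big)^{1/(\beta+2)}$. There exist a pair $\phi_*$, even in $x$ and of energy $2M$, and a $C^1$ function $z$ such that, as $t\to+\infty$,
\begin{gather*}
z(t)\sim At^\gamma,\qquad z'(t)\sim\gamma At^{\gamma-1},\\
\|\phi_*(t)-\Phi_{z(t)}\|_{z(t)}+\|\partial_t\phi_*(t)+z'(t)e\|_{L^2}=o(t^{\gamma-1}).
\end{gather*}
Moreover, for every pair $\phi$ there exist $t_0,x_0\in\R$ such that $\phi(t,x)=\phi_*(t+t_0,x-x_0)$.
\end{theo}

In the $\phi^8$ model, $M=\frac2{15}$ and $z(t)\sim At^{2/5}$ with $A\approx2.15$. The uniqueness holds in the whole energy space, without any assumption of symmetry, regularity or rate of convergence.

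\subsection{Related results}

When the vacua are non-degenerate, the kinks interact through exponential tails and a rigorous theory is available. Jendrej, Kowalczyk and Lawrie \cite{JKL} proved that the strongly interacting kink-antikink pair exists, is unique up to translations, and has a logarithmic separation. This is the result closest to Theorem \ref{thm:pair}. Jendrej and Lawrie \cite{JL1,JL2} treated clusters of any number of kinks, Chen and Jendrej \cite{CJ} constructed multi-kinks with distinct velocities, and Moutinho \cite{Mou} described two repelling kinks in the $\phi^6$ model. These works rely on the positivity of $U''$ at the vacua, which provides a spectral gap and makes the superposition of kinks a good approximation.

Long-range kinks have mostly been studied by formal and numerical methods. The exponent $4$ in the $\phi^8$ model goes back to Gonz\'alez and Estrada-Sarlabous \cite{GE}. The constants are more delicate. Manton \cite{Manton} compared several ansatzes, which give the values $15$, $48$ and $44.3$ for the coefficient of the kink-kink acceleration, and argued in favour of the last one. Christov et al.\ \cite{CDD1} showed numerically that starting from a sum of kinks can even reverse the apparent sign of the force. Their later simulations \cite{CDD2} support \eqref{Newton}. To our knowledge, neither \eqref{Newton} nor the existence of a pair had been proved for a degenerate vacuum.

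For the parabolic equation with degenerate wells, Bethuel and Smets \cite{BS} proved an algebraic motion law for fronts. The singular limit profile of Section \ref{sec:limit} appears in their work and in \cite{Manton,CDD2}. Their setting is dissipative, whereas the main difficulty here is the radiation trapped between the kinks.

Strong interactions through algebraic tails were constructed by Eychenne and Valet \cite{EV} for the fractional modified KdV equation, and our construction of accurate profiles resembles theirs. They fill the gap between two solitary waves with a plateau, and refine the ansatz by inverting the linearized operator, so that the solvability conditions produce the law of motion. They then control the error with a weighted energy that contains a term linear in the error, a device they take from \cite{MN}.

We do not treat three or more kinks, a degenerate outer vacuum, or the collision that $\phi_*$ undergoes backward in time.

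\subsection{Ideas of the proof}

Like the plateau of \cite{EV}, the profile $\Phi_z$ fills the gap. Between the kinks it is close to $z^{-\nu}P(x/z)$, where $P$ solves $P''=mP^{2m-1}$ and blows up at $\pm1$. The constant $\kappa$ is the first integral of $P$.

The gap is scale invariant, and this is the source of the difficulty. Radiation of energy $Q$ exerts a force of order $Q/z$ on the kinks. Energy conservation only gives $Q\lesssim z^{-\beta}$, so this force may be as large as the one in \eqref{Newton}, and the error may be as large as the profile. We use a localized momentum $p$, as in \cite{JKL}, with a linear correction built from the scaling generator of $P$. It satisfies
\[
Mp'=-\sigma\kappa z^{-\beta-1}+\frac{\Pi}{2z}+o(z^{-\beta-1}),
\]
where the pressure $\Pi$ is at least quadratic in the error. The bound $|\Pi|\lesssim Q$ gives Theorem \ref{thm:force}.

For infinite times the constant in this bound matters. The key estimate, valid also for errors as large as the profile, is
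\[
\Pi\leq(\theta+o(1))Q\qquad\text{for some }\theta<\beta .
\]
It says that, as the gap opens, the radiation loses energy more slowly than the interaction energy decays. A pair therefore cannot contain a fixed proportion of radiation. This gives the asymptotics of every pair. Existence follows by the compactness method of \cite{Merle,Martel}.

For uniqueness we construct an approximate solution to every order. We compare an arbitrary pair with it through a mixed energy-momentum functional, in the spirit of \cite{RS,JKL,EV}, whose monotonicity is again the inequality $\theta<\beta$. It follows that $\phi_*$ is regular and very close to the approximation. The same functional, now centred at $\phi_*$, must then vanish. Approximations of arbitrary order were used to classify threshold solutions in \cite{DM}, and modulation around an exact solution was used in \cite{JL3}.

\subsection{Outline of the paper}

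Section \ref{sec:static} studies the static profile and proves the pressure estimate. The approximate solution is built in Section \ref{sec:approx}, which is needed only for uniqueness. Section \ref{sec:mod} derives the equations of the parameters and proves Theorem \ref{thm:force}. Theorem \ref{thm:pair} is proved in Section \ref{sec:pair}.

\subsection{Notations}

We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\R)$, and $\xi=x/z$. Unless another limit is specified, $o(1)$ refers to $z\to\infty$, and $z$ is always taken large. We write $f\asymp g$ if $f\lesssim g\lesssim f$. Note that $2m\nu=2+2\nu=\beta+1$.

We fix $\zeta\in C_c^\infty(-1,1)$ with $\zeta\geq0$ and $\int\zeta H'=1$, and set
\[
e_+=H'(x-z),\quad e_-=-\sigma H'(-x-z),\quad \zeta_+=\zeta(x-z),\quad \zeta_-=-\sigma\zeta(-x-z).
\]
Thus $e=e_+-e_-$ and $\la e_\pm,\zeta_\pm\ra=1$. The Taylor remainders of $U$ and $U'$ are
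\[
R(f,w)=U(f+w)-U(f)-U'(f)w,\qquad N(f,w)=U'(f+w)-U'(f)-U''(f)w .
\]
By \eqref{hypU} and the Cauchy-Schwarz inequality,
\begin{equation}\label{basic}
|U^{(j)}(f)|\lesssim\rho^{-2-2\nu+j\nu}\ \text{ if }|f|\lesssim\rho^{-\nu},\qquad\qquad |w|\lesssim\rho^{1/2}\|w\|_z .
\end{equation}
In particular, $\|w\|_z\lesssim z^{-\beta/2}$ implies $|w|\lesssim z^{-\nu}\lesssim\rho^{-\nu}$. For $\sigma=1$ we set
\[
v(z)=\Big(\frac{2\kappa}{\beta M}\Big)^{1/2}z^{-\beta/2}.
\]
The solutions of $z'=v(z)$ are the time translates of $At^\gamma$.

\section{Static profiles}\label{sec:static}

\subsection{Properties of the linearized operator}

We call $\{x:\,||x|-z|\leq L\}$ the windows of size $L$.

\begin{lemm}\label{lem:coer}
For every large $L$ there exist $\delta_0,c_0>0$ with the following property. Let $z\geq2L$ and let $\cV$ be a bounded function such that
\begin{itemize}
\item $|\cV-U''(H(|x|-z))|\leq\delta_0$ on the windows of size $L$;
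\item $\cV\geq0$ for $|x|<z-L$, and $\cV\geq\frac12U''(1)$ for $|x|>z+L$.
\end{itemize}
Let $w\in H^1(\R)$ satisfy either $w(\pm z)=0$ or $\la w,\zeta_\pm\ra=0$. Then
\[
\int_{|x|>z-L}(w_x^2+\cV w^2)\geq0\qquad\text{and}\qquad\int(w_x^2+\cV w^2)\geq c_0\|w\|_z^2 .
\]
\end{lemm}

\begin{proof}
Choose $L_*\geq1$ such that $U''(H(r))\geq0$ for $|r|\geq L_*$. We claim that, for $L$ large and for all $f$ with $f(0)=0$ or $\int f\zeta=0$,
\begin{equation}\label{core}
\int_{-L}^L\big(f'^2+U''(H)f^2\big)\gtrsim\int_{-L}^Lf'^2+\int_{-L_*}^{L_*}f^2 .
\end{equation}
Otherwise there are $L_n\to\infty$ and $f_n$ for which the right side equals $1$ and the left side is at most $1/n$. A subsequence converges weakly in $H^1_{loc}$ and locally uniformly to some $f$ satisfying one of the constraints. We have $f\neq0$, since otherwise the left side would be at least $1-o(1)$. By Fatou's lemma, $\int(f'^2+U''(H)f^2)\leq0$.

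Let $k=H''/H'$, so that $k'+k^2=U''(H)$. At $-\infty$ we have $k\asymp|r|^{-1}$ and $U''(H)\asymp r^{-2}$. At $+\infty$ both have non-zero limits. Hence $kf^2\to0$ along some sequences tending to $\pm\infty$. An integration by parts gives $\int(f'-kf)^2\leq0$. So $f$ is a multiple of $H'$, and either constraint forces $f=0$. This proves \eqref{core}.

For $L$ fixed, the right side of \eqref{core} is equivalent to $\|f\|^2_{H^1(-L,L)}$. The inequality therefore persists under a small change of the potential. We apply it on both windows and use the sign of $\cV$ elsewhere. Hardy's inequality $\int_0^{z-L}\rho^{-2}w^2\lesssim\int_0^{z-L}w_x^2+w(z-L)^2$ and its reflection complete the proof.
\end{proof}

\subsection{The limit profile}\label{sec:limit}

Let $P$ be the solution of
\[
P''=mP^{2m-1},\qquad P'^2=P^{2m}-2\sigma\kappa,\qquad P(-\xi)=\sigma P(\xi),
\]
which is positive and increasing for $\xi>0$. By the choice \eqref{kappa} of $\kappa$, it blows up exactly at $\xi=\pm1$, and
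\begin{equation}\label{Pint}
1-\xi=\int_{P(\xi)}^\infty\frac{ds}{\sqrt{s^{2m}-2\sigma\kappa}},\qquad0\leq\xi<1 .
\end{equation}
By scaling and translation invariance, $\Lambda P:=\nu P+\xi P'$ and $P'$ both solve $g''=m(2m-1)P^{2m-2}g$.

Let $\delta\in(0,\frac12)$, to be fixed in Lemma \ref{lem:pressure}. Let $a$ be a smooth odd function, concave on $[0,\infty)$, linear on $[0,1-\delta]$ and equal to $1$ on $[1-\frac\delta2,\infty)$. Then $0\leq a'\leq(1-\delta)^{-1}$, $a'\geq1$ on $[0,1-\delta]$, and $\xi\leq a\leq1$ on $[0,1]$. We define
\[
Z=\Lambda P-aP'\ \text{ on }(-1,1),\qquad Z=0\ \text{ elsewhere}.
\]

\begin{lemm}\label{lem:Z}
On $(-1,1)$ we have $|Z|+(1-|\xi|)|Z'|\lesssim(1-|\xi|)^{2+\nu}$. If $\sigma=1$, then
\[
0\leq Z\leq(a'+C\delta^2)\,\nu P,
\]
with $C$ independent of $\delta$.
\end{lemm}

\begin{proof}
By parity we may take $\xi\geq0$. Write $Z=Z_0+(1-a)P'$ with $Z_0=\nu P-(1-\xi)P'$. As $\xi\to1$, \eqref{Pint} gives
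\[
1-\xi=\nu P^{1-m}(1+O(P^{-2m})),\qquad P'=P^m(1+O(P^{-2m})).
\]
Hence $Z_0=O(P^{1-2m})$, and $Z_0'=m\nu P'-(1-\xi)mP^{2m-1}=O(P^{-m})$. This is the first claim.

Let $\sigma=1$. For $s\geq P$ we have $s^{2m}-2\kappa\geq(s/P)^{2m}P'^2$. So \eqref{Pint} yields $(1-\xi)P'\leq\nu P$, and $Z\geq Z_0\geq0$. On $[0,1-\delta]$ we have $Z\leq\nu P\leq a'\nu P$. On $[1-\delta,1)$ we have $Z_0\leq C\delta^2\nu P$, and concavity gives $(1-a)P'\leq a'(1-\xi)P'\leq a'\nu P$.
\end{proof}

\subsection{Properties of the static profile}

For $F>0$ small, let $\Phi$ be the solution of
\begin{equation}\label{first}
\Phi''=U'(\Phi),\qquad\tfrac12\Phi'^2=U(\Phi)-\sigma F,\qquad\Phi(-x)=\sigma\Phi(x),
\end{equation}
defined as follows. If $\sigma=1$, then $\Phi(0)$ is the small positive root of $U=F$. If $\sigma=-1$, then $\Phi(0)=0$ and $\Phi'(0)>0$. In both cases $\Phi$ increases for $x>0$ until it reaches $\frac12$, at the point
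\[
z(F)=\int_{\Phi(0)}^{1/2}\frac{ds}{\sqrt{2U(s)-2\sigma F}} .
\]
We extend $\Phi$ by the two kinks for $|x|\geq z$.

\begin{lemm}\label{lem:static}
The map $F\mapsto z(F)$ is a smooth diffeomorphism from an interval $(0,F_0)$ onto an interval $(z_0,\infty)$. We write $F=F(z)$ and $\Phi=\Phi_z$. Moreover:
\begin{enumerate}
\item For every $L$, $\Phi_z(z+r)$ is a smooth function of $(F,r)$ for $r\in[-L,0]$, up to $F=0$, where it equals $H(r)$.
\item $F\sim\kappa z^{-\beta-1}$, and $z^\nu\Phi_z(z\xi)\to P(\xi)$ in $C^2_{loc}(-1,1)$.
\item $|\partial_x^j\Phi_z|\lesssim\rho^{-\nu-j}$ on $[-z,z]$ for all $j$. If $\sigma=1$, then also $\Phi_z\gtrsim\rho^{-\nu}$.
\item $E_p(\Phi_z)=2M-\big(\frac{2\sigma\kappa}\beta+o(1)\big)z^{-\beta}$.
\end{enumerate}
\end{lemm}

\begin{proof}
We first take $F$ as the parameter. The function $z(F)$ is smooth because $\Phi'(z)>0$. Item (1) is the smooth dependence on the Cauchy data $\big(\frac12,\sqrt{2U(\frac12)-2\sigma F}\big)$ at $x=z$.

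Let $x\geq0$ be such that $\Phi(x)$ is small. By \eqref{hypU},
\begin{equation}\label{lower}
2U(s)-2\sigma F\gtrsim s^{2m}-\Phi(x)^{2m}\qquad\text{for }\Phi(x)\leq s\leq\tfrac12 .
\end{equation}
If $\sigma=-1$, we also have $2U(s)+2F\gtrsim s^{2m}+F$. The substitution $s=(2F)^{1/(2m)}s'$ and dominated convergence give $(2F)^{1/(\beta+1)}z\to I_\sigma$, that is, $F\sim\kappa z^{-\beta-1}$. The function $f=z^\nu\Phi(z\,\cdot)$ solves $f''=U_z'(f)$, where
\[
U_z(f):=z^{\beta+1}U(z^{-\nu}f)\longrightarrow\tfrac12f^{2m}\quad\text{in }C^\infty_{loc}.
\]
Its Cauchy data at $0$ converge to those of $P$. This proves (2).

By \eqref{lower}, $z-x\lesssim\Phi(x)^{1-m}$, so $|\Phi|\lesssim\rho^{-\nu}$. The bounds on the derivatives follow from \eqref{first} and \eqref{basic}. If $\sigma=1$, then $\Phi'\leq\sqrt{2U(\Phi)}$, and so $\Phi\geq H(|x|-z)$. This proves (3).

Suppose that $z'(F)=0$. Then $g=\partial_F\Phi$ solves $g''=U''(\Phi)g$ on $[-z,z]$ and vanishes at $\pm z$. By (1) and (3), Lemma \ref{lem:coer} applies to $\cV=U''(\Phi)$ and gives $g=0$. But differentiating \eqref{first} gives $\Phi'g'-U'(\Phi)g=-\sigma$, a contradiction. Since $z(F)\to\infty$ as $F\to0$, the map is a diffeomorphism.

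Finally, \eqref{first} gives
\[
E_p(\Phi_z)=2\int_{\Phi(0)}^{1/2}\sqrt{2U-2\sigma F}\,ds+2\sigma Fz+2\int_{1/2}^1\sqrt{2U}\,ds .
\]
This tends to $2M$, and its derivative with respect to $z$ is $2\sigma F$. Item (4) follows.
\end{proof}

The function $\Phi_z$ has small corners at $\pm z$, which we now remove. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. For $x\geq0$, set
\[
\Psi_0(z,x)=\Phi_z(x)+\chi(x-z)\big(H(x-z)-\Phi_z(x)\big),\qquad\Psi_0(z,-x)=\sigma\Psi_0(z,x).
\]
By item (1), the functions $\Psi_0-\Phi_z$ and
\[
\cR_0:=-\partial_x^2\Psi_0+U'(\Psi_0)
\]
are supported in $z-2\leq|x|\leq z$, and they are $O(F)$ there, together with their derivatives. Thus (2)--(4) also hold for $\Psi_0$. On the supports of $\zeta_\pm$, the function $\Psi_0$ coincides with the kinks. By dominated convergence,
\begin{equation}\label{Psix}
\|\partial_x\Psi_0-e_+-e_-\|+\|a(\xi)\partial_x\Psi_0-e\|=o(1).
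\end{equation}

We define the energy of an error $(w,\eta)$ by
\[
\cQ(w,\eta)=\int\Big(\tfrac12\eta^2+\tfrac12w_x^2+R(\Psi_0,w)\Big).
\]
We have $2R(\Psi_0,w)=\cV w^2$ with $\cV=2\int_0^1(1-s)U''(\Psi_0+sw)\,ds$, and $U$ is convex near $0$. We fix $L$ large, then $\delta_1>0$ small, and apply Lemma \ref{lem:coer}. If $\|w\|_{L^\infty}\leq\delta_1$ and $\la w,\zeta_\pm\ra=0$, we obtain
\begin{equation}\label{coer}
\begin{gathered}
\cQ(w,\eta)\gtrsim\|w\|_z^2+\|\eta\|^2,\\
\int_J\Big(\tfrac12\eta^2+\tfrac12w_x^2+R(\Psi_0,w)\Big)\leq\cQ(w,\eta)\quad\text{for every interval }J\subset[-z+L,z-L].
\end{gathered}
\end{equation}

\subsection{Pressure of the error}

We define the pressure by
\[
\Pi(w,\eta)=\int\Big[a'(\xi)\Big(\tfrac12\eta^2+\tfrac12w_x^2-R(\Psi_0,w)\Big)+z^{-\nu}Z(\xi)N(\Psi_0,w)\Big]dx .
\]

\begin{lemm}\label{lem:pressure}
There exist $\delta>0$ and $\theta<\beta$ such that the following holds. Let $K>0$, $\|w\|_z\leq Kz^{-\beta/2}$, $\la w,\zeta_\pm\ra=0$ and $\eta\in L^2$. Then $|\Pi|\lesssim\cQ$, and
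\[
\Pi(w,\eta)\leq(\theta+o(1))\,\cQ(w,\eta)\qquad\text{if }\sigma=1 .
\]
The implicit constant and the $o(1)$ depend on $K$, but not on $(w,\eta)$.
\end{lemm}

\begin{proof}
By \eqref{basic} and Lemma \ref{lem:Z},
\begin{equation}\label{RNZ}
|R|\lesssim\rho^{-2}w^2,\qquad|N|\lesssim\rho^{-2+\nu}w^2,\qquad z^{-\nu}|Z|\lesssim(\rho/z)^{\beta+1}\rho^{-\nu}.
\end{equation}
With \eqref{coer}, this gives $|\Pi|\lesssim\cQ$. From now on $\sigma=1$.

\emph{Step 1: an algebraic inequality.} Let $R_\infty$ and $N_\infty$ be the remainders associated with the potential $\frac12f^{2m}$, evaluated at $(P,\omega)$ with $\omega\in\R$. With $s=1+\omega/P$, we have $R_\infty=\frac12P^{2m}r(s)$ and $PN_\infty=mP^{2m}n(s)$, where
\[
r(s)=s^{2m}-1-2m(s-1),\qquad n(s)=s^{2m-1}-1-(2m-1)(s-1).
\]
We compute
\[
r(s)-n(s)=(s-1)(s^{2m-1}-1).
\]
The quotient $(r-n)/r$ is continuous and positive on $\R$, with value $1/m$ at $s=1$ and limit $1$ at $\pm\infty$. So $n\leq(1-c_m)r$ for some $c_m>0$. Since $2m\nu=\beta+1$, there is $\theta_0\in(1,\beta)$ such that
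\[
\nu PN_\infty\leq(\theta_0+1)R_\infty .
\]
Since $R_\infty\geq0$, Lemma \ref{lem:Z} gives
\[
-a'R_\infty+ZN_\infty\leq\big(a'\theta_0+C(\theta_0+1)\delta^2\big)R_\infty .
\]
We fix $\delta$ so small that $\theta:=\theta_0(1-\delta)^{-1}+C(\theta_0+1)\delta^2<\beta$. Then, for all $\xi\in(-1,1)$ and $\omega\in\R$,
\begin{equation}\label{alg}
a'\leq\theta,\qquad-a'R_\infty+ZN_\infty\leq\theta R_\infty .
\end{equation}

\emph{Step 2: passage to $U$.} Let $\delta'<\delta/2$. On $|\xi|\geq1-\delta'$ we have $a'=0$. By \eqref{RNZ}, this region contributes at most $(C\delta'^2+o(1))\cQ$.

On $|\xi|\leq1-\delta'$, the function $\omega=z^\nu w$ is bounded. Taylor's formula and Lemma \ref{lem:static}(2) give, uniformly,
\[
z^{\beta+1}R(\Psi_0,w)=R_\infty+o(1)\omega^2,\qquad z^{\beta+1-\nu}N(\Psi_0,w)=N_\infty+o(1)\omega^2 .
\]
Moreover $z^{-\beta-1}\omega^2\lesssim\rho^{-2}w^2$. By \eqref{alg} and \eqref{coer}, this region contributes at most $(\theta+o(1))\cQ$. Since $\delta'$ is arbitrary, the lemma follows.
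\end{proof}

The parameter $\delta$ and the functions $a$ and $Z$ are now fixed.

\section{Construction of the approximation}\label{sec:approx}

In this section $\sigma=1$. We look for an approximate solution of the form $\Psi(\fz(s),x)$, where $s$ is the time and $\fz'^2=G(\fz)$. Its error in \eqref{SF} is
\[
\cR(\Psi,G)=G\,\partial_z^2\Psi+\tfrac12G'\,\partial_z\Psi-\partial_x^2\Psi+U'(\Psi).
\]

\subsection{Notation}

We introduce a vector field that follows the two kinks, and a weight:
\[
D=\partial_z+a(x/z)\partial_x,\qquad\varpi=\rho^{-\nu}\exp\Big(-\tfrac12\sqrt{U''(1)}\,(|x|-z)_+\Big).
\]
Let $X^s_l$ be the space of smooth functions $g(z,x)$, defined for large $z$, such that
\[
|\partial_x^jD^kg|\leq C_{j,k}\,z^{-s-k}\rho^{-l-j}\varpi\qquad\text{for all }j,k\geq0 .
\]
Let $S^s$ be the space of smooth functions $h(z)$ with $|h^{(k)}|\leq C_kz^{-s-k}$ for all $k$. We have
\begin{equation}\label{comm}
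[\partial_x,D]=z^{-1}a'\partial_x,\qquad[\partial_x^2,D]=2z^{-1}a'\partial_x^2+z^{-2}a''\partial_x,
\end{equation}
and $\rho\asymp z$ on the support of $a'$. The following rules are immediate.
\begin{itemize}
\item $X^s_l\subset X^{s-1}_{l+1}$. The field $D$ maps $X^s_l$ to $X^{s+1}_l$, while $\partial_x$ and $\partial_z=D-a\partial_x$ map $X^s_l$ to $X^s_{l+1}$.
\item If $f\in X^s_l$, $g\in X^{s'}_{l'}$ and $l+l'\geq1$, then $\la f,g\ra\in S^{s+s'}$. This uses $\frac d{dz}\int f=\int(Df+z^{-1}a'f)$.
\item If $f\in X^s_1$, then $\|f\|\lesssim z^{-s}$. If $f\in X^s_2$, then $\|\rho f\|\lesssim z^{-s}$.
\end{itemize}

\subsection{Approximate solution}

\begin{theo}\label{thm:approx}
For every $s_0>0$ there exist $\Psi\in\Psi_0+X^\beta_0$, even in $x$, and $G\in S^\beta$, such that
\[
\cR(\Psi,G)\in X_2^{s_0},\qquad G\sim v^2,\qquad\la\Psi-\Psi_0,\zeta_\pm\ra=0 .
\]
Moreover, $\partial_x\Psi,\partial_z\Psi\in X_1^0$, and
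\begin{gather}
zD\Psi=-z^{-\nu}Z(\xi)+o(1)\rho^{-\nu}\quad\text{uniformly in }x,\label{DPsi}\\
\|\partial_z\Psi+e\|=o(1),\qquad\|D\partial_x\Psi\|+\|D\partial_z\Psi\|=o(z^{-1}).\label{DdPsi}
\end{gather}
\end{theo}

\subsection{Construction of the profiles}

Let $\cL=-\partial_x^2+U''(\Psi_0)$ and $\zeta_0=\zeta(|x|-z)$. We begin with an estimate at fixed $z$.

\begin{lemm}\label{lem:weighted}
Let $f$ be even, with $|\partial_x^jf|\leq B\rho^{-2-j}\varpi$ for $j\leq J$. Let $g$ be an even $H^1$ function satisfying one of the following:
\begin{enumerate}
\item $-g''+U''(\Phi_z)g=f$ on $(-z,z)$, with $g(\pm z)=0$;
\item $\cL g=f+\mu\zeta_0$ on $\R$ for some $\mu\in\R$, with $\la g,\zeta_0\ra=0$.
\end{enumerate}
Then $|\partial_x^jg|\lesssim B\rho^{-j}\varpi$ for $j\leq J+2$, and $|\mu|\lesssim B$ in case (2).
\end{lemm}

\begin{proof}
In case (1) we extend $g$ by zero. Multiplying by $g$ and using Lemma \ref{lem:coer}, we get $\|g\|_z\lesssim\|\rho f\|\lesssim B$. Thus $|g|\lesssim B$ on windows of any fixed size $L$. In case (2), testing against $\zeta_0$ gives $|\mu|\lesssim B$.

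Take $L$ large. On $|x|\leq z-L$ the potential $U''(\Phi_z)$ is positive, $\Phi_z\asymp\varpi$, and
\[
\big(-\partial_x^2+U''(\Phi_z)\big)\Phi_z=U''(\Phi_z)\Phi_z-U'(\Phi_z)\gtrsim\Phi_z^{2m-1}\gtrsim\rho^{-2}\varpi .
\]
On $|x|\geq z+L$ we have $\cL\varpi\gtrsim\varpi$. The maximum principle gives $|g|\lesssim B\varpi$ in these regions. The equation then bounds $g''$, and interpolation on intervals of length comparable to $\rho$ bounds $g'$. Higher derivatives are obtained by differentiating the equation.
\end{proof}

\begin{lemm}\label{lem:symbol}
We have $\partial_x\Psi_0\in X^0_1$, $D\Psi_0\in X^1_0$, $F\in S^{\beta+1}$ and $\cR_0\in X_2^{\beta+1}$.
\end{lemm}

\begin{proof}
We show by induction on $k$ that $|\partial_x^jD^k\Phi_z|\lesssim z^{-k}\rho^{-\nu-j}$ on $[-z,z]$, for all $j$. The case $k=0$ is Lemma \ref{lem:static}(3).

Let $k\geq1$. The field $D$ is tangent to $\{x=\pm z\}$, where $\Phi_z=\frac12$. Hence $D^k\Phi_z$ vanishes at $\pm z$. Applying $D^k$ to $\Phi''=U'(\Phi)$, we find
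\[
\big(-\partial_x^2+U''(\Phi_z)\big)D^k\Phi_z=f,
\]
where $f$ involves only $D^i\Phi_z$ with $i<k$. By \eqref{comm}, \eqref{basic} and the induction hypothesis, $|\partial_x^jf|\lesssim z^{-k}\rho^{-2-\nu-j}$. Lemma \ref{lem:weighted} closes the induction.

Since $D=\partial_z$ at $x=0$, we obtain $\Phi_z(0)\in S^\nu$, and so $F=U(\Phi_z(0))\in S^{\beta+1}$. On $z-2\leq|x|\leq z$, the field $D$ is the derivative at fixed $|x|-z$. By Lemma \ref{lem:static}(1), we have $\partial_x^jD^k(\Phi_z-H(|x|-z))=O(z^{-\beta-1-k})$ there. The claims follow from the definition of $\Psi_0$.
\end{proof}

\begin{lemm}\label{lem:inverse}
Let $f\in X_2^s$ be even. There exist an even $g\in X_0^s$ and $\mu\in S^s$ such that $\cL g=f+\mu\zeta_0$ and $\la g,\zeta_\pm\ra=0$.
\end{lemm}

\begin{proof}
For each $z$, Lemma \ref{lem:coer} and the Lax-Milgram theorem give a unique solution $(g,\mu)$ with $g$ even. The flow of $D$ identifies the lines $\{z=\text{const}\}$ by diffeomorphisms that are translations near the kinks and outside them. In these coordinates we have a smooth family of invertible problems, so $(g,\mu)$ is smooth in $z$.

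Since $D\zeta_0=0$, and $a'=0$ on the support of $\zeta_0$, we have
\[
\cL Dg=Df+[\cL,D]g+\mu'\zeta_0,\qquad\la Dg,\zeta_0\ra=0 .
\]
By \eqref{comm} and Lemma \ref{lem:symbol}, the commutator $[\cL,D]$ gains a factor $z^{-1}\rho^{-2}$. We conclude by induction on the number of derivatives $D$, using Lemma \ref{lem:weighted}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:approx}}

Let $Y=\partial_z\Psi_0\in X_1^0$ and $n(z)=\|Y\|^2\in S^0$. We have $\|D\Psi_0\|=o(1)$, so \eqref{Psix} gives $\|Y+e\|=o(1)$ and $n\to2M$. Also,
\[
\cL Y=\partial_z\cR_0\in X_3^{\beta+1},\qquad\la\zeta_0,Y\ra=-2 .
\]

\emph{Step 1: iteration.} Suppose that $\Psi\in\Psi_0+X_0^\beta$, $G\in S^\beta$, and $\cR:=\cR(\Psi,G)\in X_2^s$ with $s\geq\beta+1$. This holds for $(\Psi,G)=(\Psi_0,0)$ with $s=\beta+1$. Define
\[
h=\frac2n\int_z^\infty\la\cR,Y\ra\,dz'\in S^{s-1},\qquad f=-\cR-h\,\partial_zY-\tfrac12h'Y\in X_2^{s-1}.
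\]
The choice of $h$ is the solvability condition
\[
\la f,Y\ra=-\la\cR,Y\ra-\tfrac12(nh)'=0 .
\]
Let $g\in X_0^{s-1}$ and $\mu$ be given by Lemma \ref{lem:inverse}. Pairing their equation with $Y$ gives $-2\mu=\la g,\cL Y\ra\in S^{s+\beta}$. The new error is
\begin{align*}
\cR(\Psi+g,G+h)={}&\mu\zeta_0+\big[U'(\Psi+g)-U'(\Psi)-U''(\Psi_0)g\big]\\
&+(G+h)\partial_z^2g+\tfrac12(G+h)'\partial_zg+h\,\partial_z^2(\Psi-\Psi_0)+\tfrac12h'\partial_z(\Psi-\Psi_0).
\end{align*}
The bracket equals $g\int_0^1\big(U''(\Psi+\tau g)-U''(\Psi_0)\big)d\tau$, and $\Psi-\Psi_0+\tau g\in X_0^\beta$. By \eqref{basic}, it belongs to $X_2^{s-1+\beta}$. So do all the other terms.

Each step thus improves $s$ by $\beta-1>0$, and finitely many steps reach $s_0$. In the first step $\la\cR_0,Y\ra=\frac d{dz}E_p(\Psi_0)$, so
\[
h=\frac2n\big(2M-E_p(\Psi_0)\big)\sim v^2 .
\]
The later corrections of $G$ belong to $S^{2\beta-1}$. Hence $G\sim v^2$.

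\emph{Step 2: proof of \eqref{DPsi}.} Since $D(\Psi-\Psi_0)\in X_0^{\beta+1}$, it suffices to consider $\Psi_0$. For $|x|\geq z$, both $D\Psi_0$ and $Z$ vanish. Let $\delta'<\delta/2$ be small.

On $|\xi|\leq1-\delta'$, set $f(z,\xi)=z^\nu\Phi_z(z\xi)$. Then $f\to P$, and $(z\partial_z)^2f$ is bounded by Lemma \ref{lem:symbol}. By interpolation in the variable $\log z$, we get $z\partial_zf\to0$. Therefore, uniformly in this region,
\[
z^{1+\nu}D\Phi_z=z\partial_zf-\nu f-\xi\partial_\xi f+a\,\partial_\xi f\longrightarrow-Z .
\]

On $1-\delta'\leq\xi\leq1$, the field $D$ is the derivative at fixed $z-x$. Differentiating $z-x=\int_\Phi^{1/2}(2U-2F)^{-1/2}ds$, we obtain
\[
D\Phi_z(x)=F'(z)\,\Phi_z'(x)\int_x^z\Phi_z'^{-2}.
\]
For $\delta'$ small, \eqref{first} and Lemma \ref{lem:static} give $\Phi_z'\asymp\rho^{-1-\nu}$ in this region. Hence $|zD\Phi_z|\lesssim(\rho/z)^{\beta+1}\rho^{-\nu}$. The same bound holds for $zD\Psi_0=(1-\chi)zD\Phi_z$ and, by \eqref{RNZ}, for $z^{-\nu}Z$. Since $\delta'$ is arbitrary, \eqref{DPsi} follows.

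\emph{Step 3: proof of \eqref{DdPsi}.} The first estimate follows from $\|Y+e\|=o(1)$. The functions $zD\partial_x\Psi$ and $zD\partial_z\Psi$ belong to $X_1^0$, so they are $O(\rho^{-1}\varpi)$. On windows of any fixed size they tend to zero. Indeed, there $D$ annihilates $H(|x|-z)$ and its derivatives, while $\partial_x^jD^k(\Psi-H(|x|-z))=O(z^{-\beta-k})$. We conclude by dominated convergence. \qed

\section{Modulation and proof of Theorem \ref{thm:force}}\label{sec:mod}

In this section $\sigma=\pm1$.

\subsection{Modulation}

For $\delta_2$ small and $z_1$ large, let $\cU$ be the set of fields $\phi$ in the energy space such that
\[
\|\phi(\cdot+y')-\Psi_0(z')\|_{L^\infty}<\delta_2\qquad\text{for some }z'>z_1,\ y'\in\R .
\]
For $\phi\in\cU$ we define $x_\pm=y\pm z$ by the conditions
\begin{equation}\label{ortho}
w:=\phi(\cdot+y)-\Psi_0(z),\qquad\la w,\zeta_\pm\ra=0 .
\end{equation}
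These are two decoupled scalar equations:
\[
\int\big(\phi(x_++r)-H(r)\big)\zeta(r)\,dr=0,\qquad\int\big(\sigma\phi(x_--r)-H(r)\big)\zeta(r)\,dr=0 .
\]
Their derivatives in $x_\pm$ are close to $\pm1$. So they have a unique solution near $y'\pm z'$, at a distance $O(\|\phi(\cdot+y')-\Psi_0(z')\|_{L^\infty})$ from it, and $\|w\|_{L^\infty}\leq\delta_1$. Along a solution of \eqref{SF} that stays in $\cU$, the functions $x_\pm$ are $C^1$, and
\begin{equation}\label{xdot}
\dot x_\pm=-\big(1+O(\|w\|_{L^\infty})\big)\la\phi_t,\zeta_\pm\ra .
\end{equation}
Here and below, $\phi$ and its derivatives are evaluated at $(t,x+y(t))$. We also set
\begin{gather*}
u_\pm=-\frac1M\la\phi_t,e_\pm\ra,\qquad u=\frac{u_+-u_-}2,\qquad\bar u=\frac{u_++u_-}2,\\
\eta=\phi_t+u_+e_++u_-e_-,\qquad Q=\cQ(w,\eta)+M\bar u^2\geq0 .
\end{gather*}

\subsection{System of ODE}

Let $W$ be an even $C^2$ function with $W(0)=0$ and $W'=\sqrt{2U}$ on $[0,1]$. We define a corrected half-distance and a corrected velocity by
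\[
\tilde z=\frac1{2M}\int\big(M-W(\phi)\big)dx,\qquad p=-\frac1{2M}\int\phi_t\,\big(a(\xi)\phi_x+z^{-1-\nu}Z(\xi)\big)dx .
\]

\begin{propo}\label{prop:ODE}
Let $K\geq0$. Let $\phi$ be a solution of \eqref{SF} such that, on some time interval, $\phi(t)\in\cU$ and $E(\phi)\leq2M+Kz^{-\beta}$, with $z$ large. On this interval,
\begin{gather}
\|w\|_z+\|\phi_t\|\lesssim z^{-\beta/2},\qquad\|w\|_{L^\infty}\lesssim z^{-\nu},\label{apriori}\\
\tilde z=z+O(1),\qquad p=u+o(z^{-\beta/2}),\qquad\tilde z'=p+o(z^{-\beta/2}),\label{zp}\\
\dot x_\pm=\pm p+O(\sqrt Q)+o(z^{-\beta/2}),\label{xp}\\
E(\phi)-2M=Mp^2-\frac{2\sigma\kappa}\beta z^{-\beta}+Q+o(z^{-\beta}),\label{energy}\\
Mp'=-\sigma\kappa z^{-\beta-1}+\frac{\Pi(w,\eta)}{2z}+o(z^{-\beta-1}).\label{force}
\end{gather}
The constants and the $o(\cdot)$ terms depend only on $U$ and $K$.
\end{propo}

By \eqref{apriori}, such a solution cannot leave $\cU$ while $z$ remains large.

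\begin{proof}
\emph{Step 1: energy.} We have
\[
E(\phi)=E_p(\Psi_0)+\la\cR_0,w\ra+\cQ(w,\phi_t),\qquad|\la\cR_0,w\ra|\lesssim z^{-\beta-1}\|w\|_z .
\]
Lemma \ref{lem:static}(4), \eqref{coer} and \eqref{basic} give \eqref{apriori}. Since $\|e_\pm\|^2=M$ and $\la e_+,e_-\ra=o(1)$,
\[
\tfrac12\|\phi_t\|^2=M(u^2+\bar u^2)+\tfrac12\|\eta\|^2+o(z^{-\beta}).
\]
This proves \eqref{energy} with $u$ in place of $p$. By \eqref{xdot}, $\dot x_\pm=u_\pm+O(\|\eta\|)+o(z^{-\beta/2})$.

\emph{Step 2: corrected parameters.} For $|x|\leq z$ we have $|\phi|\lesssim\rho^{-\nu}$, so $|W(\phi)|\lesssim\rho^{-\beta}$. For $|x|\geq z$ we have $|M-W(\phi)|\lesssim(|\phi|-1)^2$. Thus $\tilde z=z+O(1)$.

Next, $|W'(\phi)-W'(\Psi_0)|\lesssim\rho^{-1}|w|$, and $\|W'(\Psi_0)-e\|=o(1)$ by dominated convergence. Hence
\[
\tilde z'=-\frac1{2M}\la W'(\phi),\phi_t\ra=u+o(z^{-\beta/2}).
\]
By \eqref{Psix}, $\|a\phi_x+z^{-1-\nu}Z-e\|=o(1)$, so $p=u+o(z^{-\beta/2})$. This proves \eqref{zp}, \eqref{xp} and \eqref{energy}.

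\emph{Step 3: force.} We apply the identity \eqref{virial} of Appendix \ref{app}, in the original coordinates, with
\[
f_1=a\Big(\frac{x-y}z\Big),\qquad f_0=z^{-1-\nu}Z\Big(\frac{x-y}z\Big).
\]
We have $|\dot y|+|\dot z|\lesssim z^{-\beta/2}$, so $|\partial_tf_1|\lesssim z^{-1-\beta/2}$ and $\|\partial_tf_0\|\lesssim z^{-1-\beta}$. On the support of $a'$, the $L^2$ norm of $\phi_x$ is $O(z^{-\beta/2})$. The last integral of \eqref{virial} is therefore $O(z^{-1-3\beta/2})$.

In the other two integrals we substitute $\phi=\Psi_0+w$. With $f(\xi)=z^\nu\Psi_0(z,z\xi)$ and $\omega(\xi)=z^\nu w(z\xi)$, we find
\[
2Mp'=z^{-\beta-1}(J_0+J_1)+z^{-1}\Pi(w,\phi_t)+o(z^{-\beta-1}),
\]
where
\begin{align*}
J_0&=\int_{-1}^1\Big[a'\big(\tfrac12f'^2-U_z(f)\big)+Z'f'+ZU_z'(f)\Big]d\xi,\\
J_1&=\int_{-1}^1\Big[a'\big(f'\omega'-U_z'(f)\omega\big)+Z'\omega'+ZU_z''(f)\omega\Big]d\xi .
\end{align*}
On the support of $a'$, the $L^2$ norm of $\phi_t-\eta$ is $o(z^{-\beta/2})$. Hence $\Pi(w,\phi_t)=\Pi(w,\eta)+o(z^{-\beta})$.

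We have $|f|\lesssim(1-|\xi|)^{-\nu}$ and $|f'|\lesssim(1-|\xi|)^{-1-\nu}$. By Lemma \ref{lem:Z}, the integrand of $J_0$ and the coefficients of $\omega$ and $\omega'$ in $J_1$ are uniformly bounded. By \eqref{apriori}, $\omega$ is bounded in $H^1(-1,1)$. Up to $o(1)$, we may therefore replace $f$ by $P$ and $U_z(f)$ by $\frac12P^{2m}$. We get
\[
J_0=-\sigma\kappa\int_{-1}^1a'+\big[ZP'\big]_{-1}^1+o(1)=-2\sigma\kappa+o(1).
\]

Let $V=m(2m-1)P^{2m-2}$. Since $Z=\Lambda P-aP'$, $(\Lambda P)''=V\Lambda P$ and $P'''=VP'$, the limiting integrand of $J_1$ is an exact derivative:
\[
a'(P'\omega'-P''\omega)+Z'\omega'+ZV\omega=\Big(\big((\Lambda P)'-aP''\big)\omega\Big)' .
\]
Near $\pm1$ we have $(\Lambda P)'-aP''=Z'$, which tends to $0$. Hence $J_1=o(1)$, and \eqref{force} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:force}}

Here $o(1)$ refers to $\lambda\to\infty$. Let $h=Mq'^2-\frac{2\sigma\kappa}\beta q^{-\beta}$, which is constant. By \eqref{basic}, the initial data belong to $\cU$, and
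\[
z(0)=\lambda q(0)+o(1),\qquad y(0)=o(1),\qquad u(0)=\lambda^{-\beta/2}(q'(0)+o(1)).
\]
Expanding the energy around $\Psi_0(\lambda q(0))$ gives $E(\phi_\lambda)=2M+\lambda^{-\beta}(h+o(1))$.

Use the slow time $s=\lambda^{-1-\beta/2}t$. Let $[0,S')\subset[0,S]$ be the maximal interval on which $\phi_\lambda\in\cU$ and $\frac12\min q<z/\lambda<2\max q$. Proposition \ref{prop:ODE} applies there, with $K$ independent of $\lambda$. Set
\[
z_\lambda=\tilde z/\lambda,\qquad p_\lambda=\lambda^{\beta/2}p,\qquad\Delta=|z_\lambda-q|+|p_\lambda-q'| .
\]
By \eqref{energy}, $\lambda^\beta Q\lesssim\Delta+o(1)$. By \eqref{zp}, \eqref{force} and the bound $|\Pi|\lesssim Q$,
\[
\frac{dz_\lambda}{ds}=p_\lambda+o(1),\qquad M\frac{dp_\lambda}{ds}=-\sigma\kappa z_\lambda^{-\beta-1}+O(\Delta)+o(1).
\]
Since $\Delta(0)=o(1)$, Gronwall's lemma gives $\Delta=o(1)$ uniformly. With \eqref{apriori}, this improves both conditions defining $S'$, so the estimates hold on all of $[0,S]$. In particular $Q=o(\lambda^{-\beta})$. The bound on the error follows from \eqref{coer}, and the $C^1$ convergence of $x_\pm$ follows from \eqref{xp}. \qed

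\section{Proof of Theorem \ref{thm:pair}}\label{sec:pair}

In this section $\sigma=1$. Consider a solution of energy $2M$ while it is in $\cU$, and set $k=p/v(\tilde z)$. Since $Mv^2=\frac{2\kappa}\beta z^{-\beta}$, estimates \eqref{zp} and \eqref{energy} become
\begin{equation}\label{kQ}
\tilde z'=v\,(k+o(1)),\qquad Q=Mv^2\,(1-k^2+o(1)).
\end{equation}
In particular $|k|\leq1+o(1)$. By \eqref{force} and Lemma \ref{lem:pressure},
\[
p'\leq\frac{v^2}{2z}\big(-\beta+\theta(1-k^2)+o(1)\big).
\]
Since $k'=p'/v+\beta k\tilde z'/(2\tilde z)$, we obtain
\begin{equation}\label{kprime}
k'\leq\frac v{2z}\Big(-(\beta-\theta)(1-k^2)+o(1)\Big).
\end{equation}

\subsection{Asymptotics of a pair}

\begin{propo}\label{prop:asymp}
Let $\phi$ be a pair. Then $E(\phi)=2M$, and $\phi(t)\in\cU$ for large $t$. As $t\to\infty$,
\[
z\sim At^\gamma,\qquad\dot z\sim v(z),\qquad\|w\|_z+\|\phi_t+v(z)e\|=o(v(z)).
\]
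\end{propo}

\begin{proof}
\emph{Step 1: the solution enters $\cU$.} Let $\overline W(\phi)=\int_0^\phi\sqrt{2U}$. This function is strictly increasing on a neighbourhood of $[0,1]$. Let $x_0=x_0(t)$ be a point where $\phi(t)$ is minimal. Bogomolny's identity reads
\[
E(\phi)=2M-2\overline W(\phi(x_0))+\tfrac12\|\phi_t\|^2+\tfrac12\big\|\phi_x-\operatorname{sgn}(x-x_0)\sqrt{2U(\phi)}\big\|^2 .
\]
So the last norm tends to $0$ as $t\to\infty$.

Choose $x_1<x_0<x_2$ with $\phi(x_1)=\phi(x_2)=\frac12$. The function $\sqrt{2U}$ is locally Lipschitz. By Gronwall's lemma, $\phi(x_2+r)-H(r)\to0$ uniformly for $r$ bounded and $x_2+r\geq x_0$. Since $\phi(x_0)\to0$, this forces $x_2-x_0\to\infty$. In the same way, $x_0-x_1\to\infty$ and $\phi(x_1-r)\to H(r)$ locally uniformly.

The energy on an interval bounds the total variation of $\overline W(\phi)$ on it. Thus the intervals $[x_i-L,x_i+L]$ together carry an energy at least $2M-\varepsilon_L-o(1)$, where $\varepsilon_L\to0$ as $L\to\infty$. On their complement, the variation of $\overline W(\phi)$ is then at most $\varepsilon_L+o(1)$. So $\phi$ is uniformly close to $0$ between the two intervals, and to $1$ outside them. Hence $\phi(t)\in\cU$ for large $t$, and $z\to\infty$. Now \eqref{energy}, with $K=0$, gives $E(\phi)\geq2M-Cz^{-\beta}$. Therefore $E(\phi)=2M$.

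\emph{Step 2: $k\to1$.} We have $|\tilde z'|\lesssim v$ and $\tilde z\to\infty$, so $\int^\infty(v/z)\,dt=\infty$. Let $\varepsilon\in(0,\frac12)$. By \eqref{kprime} and \eqref{kQ}, for large $t$,
\[
k'\leq-c_\varepsilon\,v/z\ \text{ whenever }|k|\leq1-\varepsilon,\qquad\tilde z'<0\ \text{ whenever }k\leq-\tfrac12,
\]
with $c_\varepsilon>0$. If $k\leq1-\varepsilon$ at one such time, then $k\leq-\frac12$ from some later time on. This contradicts $\tilde z\to\infty$. Hence $k\to1$.

By \eqref{kQ}, $Q=o(v^2)$ and $\tilde z'\sim v(\tilde z)$. Integrating gives $z\sim At^\gamma$. The other claims follow from \eqref{coer}, \eqref{zp} and \eqref{xp}.
\end{proof}

\subsection{Existence}\label{sec:existence}

Let $z_n\to\infty$. Let $\phi_n$ be the solution with data $(\Psi_0(z_n),-c_ne)$ at time $0$, where $c_n>0$ is chosen so that $E(\phi_n)=2M$. This is possible because $E_p(\Psi_0(z_n))<2M$. The solution is even in $x$, so $y=0$. Also $k(0)\to1$ as $n\to\infty$.

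Fix $z_2$ large, independently of $n$, such that the following holds as long as $\tilde z\geq z_2$:
\begin{itemize}
\item the solution stays in $\cU$;
\item $k'<0$ whenever $k=\frac12$;
\item $\frac14v\leq\tilde z'\leq2v$ whenever $k\geq\frac12$.
\end{itemize}
Going backward in time, $k$ cannot reach $\frac12$ while $\tilde z\geq z_2$. Indeed, at the first such time we would have $k'\geq0$. So $\tilde z$ reaches $z_2$ at some time $-T_n$, and $T_n\to\infty$. We translate this time to $0$. Then, uniformly in $n$,
\[
z(t)\asymp(1+t)^\gamma,\qquad\|w(t)\|_z+\|\partial_t\phi_n(t)\|\lesssim z^{-\beta/2}\qquad\text{for }t\in[0,T_n].
\]

For every $T$, the sequence $(\phi_n-1,\partial_t\phi_n)$ is thus bounded in $L^\infty([0,T],H^1\times L^2)$. By Appendix \ref{app}, a subsequence converges locally uniformly to an even solution $\phi_*$ with $E(\phi_*)\leq2M$. By \eqref{apriori},
\[
\phi_n(t,x)\geq-C(1+t)^{-\nu\gamma},\qquad\phi_n(t,0)\leq C(1+t)^{-\nu\gamma}.
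\]
These bounds pass to the limit, so $\phi_*$ is a pair. Since $\|\Psi_0-\Phi_z\|_z=O(F)$, Proposition \ref{prop:asymp} gives the asymptotics stated in Theorem \ref{thm:pair}.

\subsection{Monotonicity}

Let $(\Psi,G)$ be given by Theorem \ref{thm:approx} with $s_0=20/\gamma$. Let $\fz(s)$ solve $\fz'=\sqrt{G(\fz)}$ for large $s$, and set
\[
c=\fz',\qquad\Omega_0(s,x)=\Psi(\fz(s),x).
\]
Then $\fz\sim As^\gamma$, $c\sim v(\fz)$ and $c'=O(c^2/\fz)$.

For a function $\Omega(s,x)$, write $\cG=\Omega_{ss}-\Omega_{xx}+U'(\Omega)$. If $\Omega=\Omega_0$, then $\cG$ and each of its derivatives are $O(s^{-20})$ in $L^2$. Moreover $\frac d{ds}E(\Omega_0)=\la\cG,\partial_s\Omega_0\ra$ and $E(\Omega_0)\to2M$. Hence $|E(\Omega_0(s))-2M|\lesssim s^{-19}$.

We consider two kinds of reference functions:
\begin{itemize}
\item[(A)] $\Omega=\Omega_0$.
\item[(B)] $\Omega$ is a solution of \eqref{SF} of energy $2M$. The derivatives of $\Omega-\Omega_0$ in $(s,x)$, of orders $0$ to $3$, are continuous with values in $L^2$ and are $O(s^{-5})$ in $L^2$.
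\end{itemize}

\begin{propo}\label{prop:rigid}
Let $\phi$ be a pair. In case (A), there is a space-time translate $\hat\phi$ of $\phi$ such that
\[
\|\hat\phi(t)-\Omega_0(t)\|_{H^1}+\|\partial_t\hat\phi(t)-\partial_s\Omega_0(t)\|\lesssim t^{-16}.
\]
In case (B), $\phi$ is a space-time translate of $\Omega$.
\end{propo}

\begin{proof}
We write $z=\fz(s)$ and set
\[
b(s,x)=c\,a(x/z),\qquad\tilde D=\partial_s+b\,\partial_x .
\]
On functions of $(\fz(s),x)$ we have $\tilde D=cD$. Also $b_x=ca'/z$ and $b_s=O(c^2/z)$.

\emph{Step 1: bounds on the reference.} We have $\partial_s\Omega_0=c\,\partial_z\Psi$, $\partial_s^2\Omega_0\in X_2^\beta$ and $\partial_s\partial_x\Omega_0\in X_2^{\beta/2}$. Theorem \ref{thm:approx} and \eqref{Psix} give
\begin{equation}\label{ref}
\begin{gathered}
\|\Omega-\Psi_0\|_z=o(c),\qquad\Omega-\Psi_0=o(1)\rho^{-\nu},\\
\|\Omega_s+ce\|=o(c),\qquad\|\Omega_x-e_+-e_-\|=o(1),\\
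\tilde D\Omega=-\frac cz\big(z^{-\nu}Z+o(1)\rho^{-\nu}\big),\qquad\|\tilde D\Omega_s+c'e\|=o(c^2/z),\qquad\|\tilde D\Omega_x\|=o(c/z),\\
\|\rho\,\Omega_{ss}\|\lesssim c^2,\qquad\|\rho(\tilde D\Omega_{ss}+b_x\Omega_{ss})\|\lesssim c^3/z,\qquad\|\rho(\tilde D\Omega_{sx}+b_x\Omega_{sx})\|\lesssim c^2/z .
\end{gathered}
\end{equation}
These bounds also hold in case (B). Indeed, the contributions of $\Omega-\Omega_0$ are $O(s^{-4})$ even after multiplication by $\rho$, while $c^3/z\gg s^{-3}$ and $cz^{-1-\nu}\gg s^{-2}$.

\emph{Step 2: modulation in time and space.} For large $t$ we choose $C^1$ functions $\tau(t)$ and $y(t)$ such that
\[
w:=\phi(t,\cdot+y)-\Omega(\tau)\qquad\text{satisfies}\qquad\la w,\zeta_\pm\ra=0,
\]
where now $z=\fz(\tau)$. In case (A), $(z,y)$ are the parameters of \eqref{ortho}, because $\la\Psi-\Psi_0,\zeta_\pm\ra=0$. In case (B), they are given by the implicit function theorem in the variables $(z,y)$, and they differ from those of \eqref{ortho} by $O(t^{-5})$. In both cases $\tau\sim t$. In the rest of the proof we set
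\[
\eta=\phi_t(t,\cdot+y)-\Omega_s(\tau),\qquad\|\bw\|=\|w\|_z+\|\eta\| .
\]
By Proposition \ref{prop:asymp} and \eqref{ref},
\begin{equation}\label{small}
\|\bw\|=o(c).
\end{equation}

We have $w_t=\eta-(\dot\tau-1)\Omega_s+\dot y(\Omega_x+w_x)$. By \eqref{ref}, $\la\Omega_s,\zeta_\pm\ra=\mp c+o(c)$ and $\la\Omega_x,\zeta_\pm\ra=1+o(1)$. Differentiating the orthogonality conditions therefore gives
\begin{equation}\label{rates}
c\,|\dot\tau-1|+|\dot y|\lesssim\|\bw\| .
\end{equation}
In particular $\dot\tau\to1$ and $\dot z\sim c$.

Let $\iota=1$ in case (A) and $\iota=0$ in case (B). Expanding the energy around $\Omega(\tau)$, we have
\[
2M-E(\Omega(\tau))=\la\eta,\Omega_s\ra+\la w,\cG-\Omega_{ss}\ra+O(\|\bw\|^2).
\]
With \eqref{ref} and \eqref{small}, this yields
\begin{equation}\label{etae}
|\la\eta,e\ra|\lesssim o(1)\|\bw\|+\iota\,c^{-1}t^{-19}.
\end{equation}

\emph{Step 3: the functional.} Define
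\[
\cH=\int\Big(\tfrac12\eta^2+\tfrac12w_x^2+R(\Omega,w)+b\,\eta\,w_x\Big).
\]
By \eqref{ref}, \eqref{basic} and \eqref{coer},
\[
\cH=(1+o(1))\,\cQ(w,\eta)\asymp\|\bw\|^2 .
\]
We regard $\cH$ as a function of three independent variables $(t,s,y)$, evaluated at $s=\tau(t)$ and $y=y(t)$. Then
\[
\frac{d\cH}{dt}=\cH_0+(\dot\tau-1)\cH_1+\dot y\,\cH_2,\qquad\cH_0=(\partial_t+\partial_s)\cH,\quad\cH_1=\partial_s\cH,\quad\cH_2=\partial_y\cH .
\]
We use $\partial_fR(f,w)=N(f,w)$ and $\partial_wR(f,w)=N(f,w)+U''(f)w$, together with the equations obtained by differentiating $\cG$. After integration by parts,
\begin{align*}
\cH_0&=\int\Big[N(\Omega,w)\,\tilde D\Omega-b_x\Big(\tfrac12\eta^2+\tfrac12w_x^2-R(\Omega,w)\Big)+b_s\eta w_x-\cG(\eta+bw_x)\Big],\\
\cH_1&=\int\Big[-\eta\,\tilde D\Omega_s+w\big(\tilde D\Omega_{ss}+b_x\Omega_{ss}-\cG_s\big)+b_s\eta w_x\Big],\\
\cH_2&=\int\Big[\eta\,\tilde D\Omega_x-w\big(\tilde D\Omega_{sx}+b_x\Omega_{sx}-\cG_x\big)-b_x\eta w_x\Big].
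\end{align*}
These formulas are first derived for smooth $\phi$. Their integrated form extends to the energy space by continuity of the flow.

By \eqref{ref} and \eqref{RNZ}, the first two terms of $\cH_0$ reproduce the pressure:
\[
\cH_0=-\frac cz\Big(\Pi(w,\eta)+o(1)\|\bw\|^2\Big)+O\big(\iota\,t^{-20}\|\bw\|\big).
\]
By \eqref{ref} and \eqref{small},
\[
|\cH_1|\lesssim\frac{c^2}z\Big(|\la\eta,e\ra|+o(1)\|\bw\|\Big),\qquad|\cH_2|=o(1)\frac cz\|\bw\| .
\]
We combine these estimates with \eqref{rates}, \eqref{etae} and Lemma \ref{lem:pressure}. Fix $\theta'\in(\theta,\beta)$. For large $t$,
\begin{equation}\label{mono}
\frac{d\cH}{dt}\geq-\theta'\,\frac{\dot z}z\,\cH-C\iota\,t^{-19}\sqrt{\cH}.
\end{equation}

\emph{Step 4: integration from infinity.} Let $\mathcal Y=z^{\theta'}\cH\geq0$. By \eqref{small}, $\cH=o(z^{-\beta})$. Since $\theta'<\beta$, we have $\mathcal Y\to0$. By \eqref{mono},
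\[
\mathcal Y'\geq-C\iota\,z^{\theta'/2}t^{-19}\sqrt{\mathcal Y}.
\]
Integrating on $[t,\infty)$ gives $\sup_{[t,\infty)}\sqrt{\mathcal Y}\lesssim\iota\,z^{\theta'/2}t^{-18}$. Hence $\|\bw\|\lesssim\iota\,t^{-18}$.

In case (B), we obtain $w=\eta=0$ for large $t$. By \eqref{rates}, $\tau-t$ and $y$ are then constant. So $\phi$ is a translate of $\Omega$ for large times, and hence for all times.

In case (A), \eqref{rates} gives $|\dot\tau-1|+|\dot y|\lesssim t^{-17}$. Thus $\tau-t$ and $y$ have finite limits, which they approach at the rate $t^{-16}$. Moreover $\|w\|_{H^1}\lesssim z\|w\|_z\lesssim t^{-17}$, and the first derivatives of $(\Omega_0,\partial_s\Omega_0)$ are bounded in $H^1\times L^2$. The estimate follows.
\end{proof}

\subsection{Conclusion}

We apply Proposition \ref{prop:rigid}, case (A), to the pair $\phi_*$ of Section \ref{sec:existence}. Let $\hat\phi_*$ be the resulting translate and let $g=\hat\phi_*-\Omega_0$. Then $\|(g,g_t)\|_{H^1\times L^2}\lesssim t^{-16}$, and
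\[
g_{tt}-g_{xx}+g=f:=g-\big(U'(\Omega_0+g)-U'(\Omega_0)\big)-\cG ,
\]
where $\cG$ is the error of $\Omega_0$. For $j\geq1$ and $\|g\|_{H^j}\leq1$, we have $\|f\|_{H^j}\lesssim\|g\|_{H^j}+t^{-20}$. Since $(g,g_t)\to0$ in $H^1\times L^2$, Duhamel's formula for the Klein-Gordon equation holds from $t=+\infty$. It gives
\[
\|(g,g_t)(t)\|_{H^{j+1}\times H^j}\lesssim\int_t^\infty\|f\|_{H^j}.
\]
Applying this with $j=1$ and then $j=2$, we obtain $\|(g,g_t)\|_{H^3\times H^2}\lesssim t^{-14}$. The equation then bounds $g_{tt}$ in $H^1$ and $g_{ttt}$ in $L^2$ at the same rate.

Thus $\hat\phi_*$ is a reference function of type (B). By Proposition \ref{prop:rigid}, every pair is a translate of $\hat\phi_*$, and hence of $\phi_*$. This completes the proof of Theorem \ref{thm:pair}. \qed

\appendix

\section{Well-posedness}\label{app}

Let $\phi_\infty$ be a smooth function equal to a vacuum near each of $\pm\infty$. The energy space consists of the data $(\phi,\phi_t)$ with $(\phi-\phi_\infty,\phi_t)\in H^1\times L^2$. The map $\phi\mapsto U'(\phi)$ is Lipschitz from bounded subsets of $\phi_\infty+H^1$ to $L^2$. The contraction principle gives local existence, uniqueness, continuous dependence and persistence of regularity. Since $U\geq0$, the energy bounds $\|\phi_t\|$ and $\|\phi_x\|$. So $\|\phi-\phi_\infty\|_{H^1}$ grows at most linearly, and solutions are global.

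Suppose that a sequence of solutions is bounded in the energy space on every interval $[0,T]$. By the Arzel\`a-Ascoli theorem, a subsequence converges locally uniformly, and its initial data converge weakly. The limit is a weak solution that is locally bounded in the energy space. It satisfies Duhamel's formula, so it is the solution issued from the limit data. Its energy is at most the lower limit of the energies.

Finally, let $f_1(t,x)$ and $f_0(t,x)$ be $C^1$ functions such that $\partial_{t,x}f_1$ and $f_0$ have compact support in $x$, locally uniformly in $t$. Then
\begin{equation}\label{virial}
\begin{aligned}
\frac d{dt}\int\phi_t(f_1\phi_x+f_0)={}&-\int\partial_xf_1\Big(\tfrac12\phi_t^2+\tfrac12\phi_x^2-U(\phi)\Big)-\int\big(\partial_xf_0\,\phi_x+f_0U'(\phi)\big)\\
&+\int\phi_t\big(\partial_tf_1\,\phi_x+\partial_tf_0\big).
\end{aligned}
\end{equation}
For smooth solutions this is an integration by parts. The general case follows by density.

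\end{document}
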